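\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Oo}{\mathcal O}
\newcommand{\T}{\mathcal T}
\newcommand{\ov}{\overline}
\newcommand{\FJ}{\operatorname{FJ}}
\newcommand{\Jac}{\operatorname{Jac}}

\title{Whittaker coefficients of theta functions on the $4r$-fold cover of $Sp_{2r}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a number field containing the $8r$-th roots of unity and let $\Theta$ be the theta representation of the $4r$-fold cover of $Sp_{2r}$ over $F$. The Hecke relations do not determine the Whittaker coefficients of $\Theta$ at squarefree indices. We determine them up to sign, in every rank. At a prime, the square of the coefficient is twice a product of $r$ Gauss sums, times a constant coming from the bad places. In rank one this is the formula conjectured by Patterson for the biquadratic theta function. We also prove that $\Theta$ is generic for a given character if and only if it is so at every place, and that its local Whittaker models are then unique, even at the places dividing $4r$. If $r$ is a power of $2$, we find all the characters for which this happens.
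\end{abstract}

\section{Introduction}

Let $r\geq 1$, let $n=4r$ and let $F$ be a number field which contains the $2n$-th roots of unity. Let $\Theta$ be the theta representation of the $n$-fold cover of $Sp_{2r}(\A)$, that is, the leading residue of the Borel Eisenstein series. The torus orbits of generic characters of the maximal unipotent subgroup are represented by characters $\psi_m$ with $m\in F^*/F^{*2}$, and the similitude group $GSp_{2r}$ permutes them transitively. At an unramified place $\Theta$ has at most one Whittaker functional for each $\psi_m$, but local theory does not compare different square classes. For the double cover, Szpruch \cite{Sz} used this splitting into square classes to describe the non-unique spherical Whittaker functions on the similitude group. The global question is which combination of the local functionals an automorphic form selects. For $\Theta$ this means finding the coefficients $\tau(m)$ for squarefree $m$. They are residues of multiple Dirichlet series of Gauss sums which have no Euler product.

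Our main result, Theorem \ref{main}, is the formula
\begin{equation}\label{intro}
\tau(m)^2=C\cdot g_1(m)g_3(m)\cdots g_{2r-1}(m)\prod_{p\mid m}\bigl(1+\gamma_p(m)\bigr).
\end{equation}
Here $g_j(m)$ is the normalized Gauss sum of the $j$-th power of the $n$-th power residue symbol, and $\gamma_p(m)=\pm1$ is a Weil index. The constant $C$ depends only on the vector chosen at the bad places and on the class of $m$ modulo $n$-th powers there. In particular the $\tau(m)$ satisfy the Ramanujan bound.

Theorem \ref{locglob} shows that $\Theta$ is $\psi_m$-generic as soon as all its local components are. If $r$ is a power of $2$, this happens exactly when all the Weil indices $\gamma_v(m)$ equal $1$, see Theorem \ref{dyadic}. Thus \eqref{intro} evaluates infinitely many non-zero coefficients in each of these ranks. For other $r$ the formula and the local-global principle hold as well. However, we do not decide local genericity at the places dividing $n$ in that case, so we do not exclude $C=0$.

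For $r=1$, \eqref{intro} is the conjecture of Patterson \cite{Pa}, refined by Eckhardt and Patterson \cite{EP}, over fields containing the eighth roots of unity. Hoffstein \cite{Ho} proved it over rational function fields. Over number fields it is still quoted as a conjecture in \cite{FDH}. Our main concern is $r\geq2$, where we know of no earlier formula, even a conjectural one. The degree $4r$ appears in Gao's classification \cite{Ga} of theta representations with a unique unramified Whittaker model. It is the one case in his list where uniqueness does not single out the exceptional character, and this reflects the dependence on $m$.

The idea of attacking such questions by descent is due to Friedberg and Ginzburg \cite{FG1,FG2}. They predicted that Patterson's relation is the first of a series, and they studied descents from $SO_7$ and from odd degree covers of symplectic groups. They showed that their descents have a non-zero projection to theta, but left open that the two agree. Descent is also the tool of Lapid and Mao \cite{LM} for Whittaker coefficients on the double cover. The representation from which we descend was studied for $r=1$ by Leslie \cite{Le}.

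Our proof has two parts. The first shows that, for functions which look like $\Theta$ at almost all places, the Whittaker coefficient is determined by the constant term. This replaces the identification of the descent with theta. It rests on a pole of a regularized Rankin--Selberg integral \cite{Za} against the quadratic theta function. In rank one, integrals of this kind appear in \cite{CFH}.

The second part uses the theta representation of $Sp_{4r}$. Its Fourier coefficients for the orbit $(2r,2r)$ are indexed by binary quadratic forms. By the first part, the coefficient at $mx^2+m'y^2$ is $C_m\tau(m')$ times explicit local factors, with $C_m$ independent of $m'$. Interchanging $x$ and $y$ shows that $C_m$ is essentially $\tau(m)$. The form $mx^2-m^{-1}y^2$ is hyperbolic for every $m$, so $C_m\tau(m)$ is essentially constant. The local factors in these two statements give the right side of \eqref{intro}.

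Sections \ref{notation} and \ref{groups} contain notation and standard facts. Section \ref{reps} contains the local computations. The two parts of the argument are prepared in Sections \ref{ct} and \ref{descent}, and the main result is proved in Section \ref{last}. Section \ref{app} treats the dyadic places when $r$ is a power of $2$.

\section{General notation}\label{notation}

Throughout, $n=4r$ and $\mu_{2n}\subset F$. So all infinite places are complex, and $i=\sqrt{-1}$ is a $2r$-th power. Fix a non-trivial character $\psi$ of $\A/F$ and an embedding $\epsilon:\mu_n\to\mathbb C^*$. Then $\epsilon'=\epsilon^{1+2r}$ is another embedding, and $\epsilon''=\epsilon$. The Hilbert symbol of order $n$ satisfies $(a,a)_v=(-1,a)_v=1$. Let $\gamma_v(m)$ be the Weil index of $x\mapsto\psi_v(mx^2)$. It equals $\pm1$, it is $1$ at complex places, and $\prod_v\gamma_v(m)=1$ for $m\in F^*$.

A finite place $p$ is \emph{good} if $p\nmid n$ and $\psi_p$ has conductor $\Oo_p$. Let $q$ be the order of its residue field. Given a uniformizer $\pi$, put
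$$\eta(u)=\epsilon\bigl((u,\pi)_p\bigr),\qquad G(j)=q^{-1/2}\sum_{u\in(\Oo_p/\pi)^*}\eta(u)^j\psi_p(u/\pi).$$
Then $G(j)G(n-j)=1$ for $n\nmid j$. Also $\gamma_p(\pi)=G(2r)$, and $\gamma_p(u)=1$ for units $u$.

The letter $S$ denotes a finite set containing all places which are not good. We write $\A=F_S\times\A^S$, and $\Oo_S$ for the ring of $S$-integers. For squarefree $m\in\Oo_S$, let $Nm=|\Oo_S/m|$. Let $g_j(m)$ be the product over $p\mid m$ of the sums $G(j)$ formed with $\pi=m$.

\section{Groups}\label{groups}

\subsection{Linear groups}

Let $G_k=Sp_{2k}$, with diagonal torus $T$ and upper triangular unipotent subgroup $N$. The coordinates $\xi_1,\dots,\xi_k$ on $T$ give the positive roots $\xi_j\pm\xi_l$ $(j<l)$ and $2\xi_j$. Put
$$t(a)=(a,\dots,a)\in T,\qquad h(c)=(c,1,\dots,1)\in T,\qquad \psi_m(u)=\psi(u_{1,2}+\dots+u_{k-1,k}+m\,u_{k,k+1}).$$
Let $X$ be the product of the root groups of $\xi_j-\xi_1$ for $2\le j\le k$, with coordinates $x_2,\dots,x_k$.

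\subsection{Metaplectic groups}

Let $\ov G_k$ be Matsumoto's local or adelic extension of $G_k$ by $\mu_n$. It splits canonically over unipotent subgroups, over $G_k(F)$, and over $K_p=G_k(\Oo_p)$ for good $p$. Let $x_\alpha(a)$, $w_\alpha(a)$, $h_\alpha(a)$ be Steinberg's elements. The cover is normalized by
$$h_\alpha(a)h_\alpha(b)=(a,b)^{Q(\alpha)}h_\alpha(ab),$$
where $Q=1$ on long roots and $Q=2$ on short roots. We lift $(t_1,\dots,t_k)\in T$ to $\prod_j h_{2\xi_j}(t_j)$. The center $Z$ of $\ov T$ is the inverse image of the $2r$-th powers. The symbol is trivial on the group generated by $-1$ and $\pi$. Hence the elements $w_\alpha(\pm\pi^j)$ generate a group $\mathcal N$ which meets $\mu_n$ trivially.

Automorphic functions are assumed smooth, genuine and of uniform moderate growth. We write $g\phi$ for a right translate, $\phi_N$ for the constant term, and
$$W_m(\phi)=\int_{N(F)\backslash N(\A)}\phi(u)\psi_m^{-1}(u)\,du .$$
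Omitting $u_{1,2}$ from the character gives a coefficient which we call $W_m^0$.

\subsection{Fourier--Jacobi coefficients}

Let $0\leq \ell\leq k$. Let $\omega$ be the Weil representation of the Jacobi group of $G_{k-\ell}$ with central character $\psi(m\,\cdot)$, acting on Schwartz functions $\Phi$ of $k-\ell$ variables, and let $\theta_\Phi$ be the theta series. Define $\FJ_\ell(\phi,\Phi)(g)$ by integrating $\phi(ug)$ against the conjugate of $\psi(u_{1,2}+\dots+u_{\ell-1,\ell})\theta_\Phi(ug)$, over the unipotent radical with Levi factor $GL_1^\ell\times G_{k-\ell}$. This turns $\epsilon$-genuine functions on $\ov G_k$ into $\epsilon'$-genuine functions on $\ov G_{k-\ell}$. At a finite place, $\FJ_\ell(\sigma)$ denotes the corresponding coinvariants of $\sigma\otimes\ov\omega$.

We recall their constant terms from \cite[Chapter 7]{GRS}. Only unipotent groups enter, so the computation holds on covers, see \cite[\S2.2]{FG1}. One moves the first coordinate of $G_{k-\ell}$ to the front by a Weyl element, which we absorb into $\phi$. One then unfolds $\theta_\Phi$, exchanges the root $\xi_j-\xi_1$ with $\xi_1-\xi_{j+1}$ for $2\le j\le\ell$, and expands along $\xi_1-\xi_2$.

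For $J=\FJ_{k-1}(\phi,\Phi)$, a function on the $\ov{SL}_2$ of the root $2\xi_1$, the result is $J_N=J^0+J^1$, where
\begin{equation}\label{J}
J^0(g)=\int_{X(\A)}W^0_m(xg\phi)\,\ov{\omega(g)\Phi(x_k)}\,dx,\qquad
J^1(g)=\int_{X(\A)}\sum_{c\in F^*}W_m(h(c)xg\phi)\,\ov{\omega(g)\Phi(x_k)}\,dx.
\end{equation}
For $k=1$ these read $\phi_N(g)\ov{\omega(g)\Phi(0)}$ and $\sum_cW_m(h(c)g\phi)\ov{\omega(g)\Phi(c)}$. The function $J^1$ and its derivatives decrease rapidly in the cusp.

Locally, let the subscript $U$ denote the normalized Jacquet module for the stabilizer of a line. There is a surjection
\begin{equation}\label{JU}
\FJ_\ell(\sigma)_U\longrightarrow \chi_m|\cdot|^{1/2}\otimes\FJ_\ell(\sigma_U),
\end{equation}
whose kernel is compactly induced from $\FJ_{\ell+1}(\sigma)$. Here $\chi_m$ is a Weil factor, trivial on squares. The map is given by an integral like $J^0$. At a good place where $m$ is a unit, it takes unramified data to unramified data.

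\section{Representations}\label{reps}

\subsection{Principal series and theta representations}

For $\nu\in\mathbb C^k$, let $\T_v(\nu)$ be the irreducible genuine representation of $\ov T(F_v)$ on which $Z$ acts through $\prod|t_j|^{\nu_j}$. Let $I_v(\nu)$ be its normalized induction. The tensor products $\T(\nu)$ and $I(\nu)$ are realized in functions on $T(F)\backslash\ov T(\A)$ and $T(F)N(\A)\backslash\ov G_k(\A)$. Put
$$\rho_k=\tfrac1n(2k-1,\dots,3,1).$$

The local theta representation $\Theta_{k,v}$ is the image of the long intertwining operator on $I_v(\rho_k)$. It is the unique irreducible submodule of $I_v(-\rho_k)$. At a good place it has a spherical vector $v_0$, and its Jacquet module is $\T_v(-\rho_k)$. The residues of the Borel Eisenstein series at $\rho_k$ form a representation $\Theta_k$, and $\phi\mapsto\phi_N$ identifies it with $\otimes_v\Theta_{k,v}\subset I(-\rho_k)$. For these facts see \cite{KP,Ga,MW}. We write $\Theta=\Theta_r$.

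The Jacquet integral $\Jac_v(f)=\int_{N(F_v)}f(w_0u)\psi_m^{-1}(u)\,du$ takes values in $\T_v(\nu)$ and is entire in $\nu$. Every $\psi_m$-Whittaker functional on $\Theta_v$ factors through it. At a complex place $\Theta_v=I_v(-\rho_r)$ is generic. We write $\Jac_S=\otimes_{v\in S}\Jac_v$. For $f\in I(\nu)$, the value $\Jac_S(f)$ lies in $\T(\nu)$.

\subsection{Whittaker functionals at a good place}

Fix a good place. We work with vectors fixed by pro-$p$ Iwahori subgroups, as in \cite{GGK}. In the apartment $\mathbb R^k$, the group $x_\alpha(\pi^j\Oo)$ fixes $z$ when $\alpha(z)+j\geq0$. For a point or an alcove $z$, let $e_z$ be the projection onto the vectors fixed by the pro-$p$ radical of its parahoric subgroup. These projections compose along minimal galleries, and $e_{C'}:e_C\Theta_k\to e_{C}'\Theta_k$ is bijective for alcoves $C,C'$, where $e'_C=e_{C'}$. The space $e_C\Theta_k$ is isomorphic to the Jacquet module. So it is a sum of $(2r)^k$ distinct characters of $T(\Oo)$, one of them trivial.

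The coroot attached to the wall $\alpha(z)=j$ is
$$u\mapsto h_\alpha(u\pi^{-j})h_\alpha(\pi^{-j})^{-1}=(u,\pi)^{jQ(\alpha)}h_\alpha(u).$$
It acts on $T(\Oo)$-fixed vectors by $\eta^{jQ(\alpha)}$. Call the wall \emph{big} if $n\mid jQ(\alpha)$. Put $v_C=q^{d/2}e_Cv_0$, where $d$ counts the walls between $C$ and $0$ which are not big.

\begin{lem}\label{alcove}
(1) Let $C,C'$ be adjacent. If their wall is big then $v_C=v_{C'}$. Otherwise $e_{C'}v_C=q^{-1/2}v_{C'}$.\\
(2) If $g\in\mathcal N$ maps $0$ into $(2r\Z)^k$, then $gv_C$ is a positive multiple of $v_{gC}$.
\end{lem}

\begin{proof}
If the wall is not big, the Bruhat decomposition in $SL_2(\mathbb F_q)$ gives $e_Ce_{C'}v_C=q^{-1}v_C$, since a non-trivial character sums to zero. This gives the second case of (1).

The elements $g$ in (2) permute the lines $\mathbb Cv_C$, and they move any big wall to a wall through $0$. Let $E$ be a panel in such a wall. Then $e_Ev_0$ is fixed by both groups $x_{\pm\alpha}(\Oo)$, so it spans the lines on both sides. This proves (1).

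By (1) the projections preserve the rays $\mathbb R_{>0}v_C$. Hence $g$ permutes these rays up to a phase, which is a character of $g$. The phase is trivial if $g$ fixes $0$. It is also trivial for a dominant translation, because $Z$ acts on the Jacquet module by a positive character. These elements generate the group.
\end{proof}

Let $m$ be a unit or $m=\pi$. Accordingly, let $x$ be the vertex
$$x_0=(k-\tfrac12,\dots,\tfrac12)\qquad\text{or}\qquad x_1=(k,\dots,1).$$
Then $\psi_m$ defines a generic character of the finite reductive quotient at $x$. Let $C$ be the antidominant alcove at $x$, and let $\lambda$ be a $\psi_m$-Whittaker functional on $\Theta_k$. The Iwahori factorization gives
\begin{equation}\label{proj}
\lambda(v)=\lambda(e_xv)\qquad\text{if $v\in e_z\Theta_k$ and $x-z$ is dominant.}
\end{equation}
Let $s\in\mathcal N$ be a simple reflection at $x$, and let its coroot act on $v\in e_C\Theta_k$ by $\eta^j\ne1$. The identity
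$\left(\begin{smallmatrix}0&-1\\1&a\end{smallmatrix}\right)=
\left(\begin{smallmatrix}1&-1/a\\0&1\end{smallmatrix}\right)
\left(\begin{smallmatrix}1/a&0\\0&a\end{smallmatrix}\right)
\left(\begin{smallmatrix}1&0\\1/a&1\end{smallmatrix}\right)$,
together with $\lambda(s^{-1}v)=0$, gives
\begin{equation}\label{step}
\lambda(q^{1/2}s^{-1}e_{sC}v)=G(j)\lambda(v).
\end{equation}
If $m$ is a unit and the root is long, $G(j)$ must be replaced by $\eta(m)^{-j}G(j)$. With the same convention, a minimal gallery gives, for $w\in\mathcal N$ fixing $x$,
\begin{equation}\label{gallery}
\lambda(w\,v_{w^{-1}C})=\lambda(v_C)\prod_\alpha G\bigl(Q(\alpha)\alpha(x)\bigr).
\end{equation}
The product is over the positive roots whose walls separate $C$ from $w^{-1}C$. The choice of $w$ in $\mathcal N$ does not matter, since diagonal signs act trivially on $e_C\Theta_k$.

\begin{lem}\label{local}
If $k>r$ then $\Theta_k$ is not $\psi_m$-generic. If $k=r$, then $\lambda$ is determined by $\lambda(v_0)$, and a non-zero $\lambda$ exists if and only if $\gamma_p(m)=1$.
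\end{lem}

\begin{proof}
For unit $m$ compare \cite{Ga}. By the Iwasawa decomposition and \eqref{proj}, $\lambda$ is determined by its restriction to $e_C\Theta_k$. This space is a sum of lines $L_z$, indexed by $z\in x+\Z^k$ modulo $2r$, where $L_z$ is spanned by a translate of $v_{C+z-x}$. If $z$ lies on a big wall of a simple root, then $\lambda(L_z)=0$ by Lemma \ref{alcove}. Otherwise \eqref{step} relates $L_z$ to $L_{sz}$.

So $\lambda(L_z)=0$ unless the coordinates of $z$ are non-zero and distinct up to sign modulo $2r$. There are only $r$ such classes of coordinates. Hence no $z$ survives if $k>r$, and only the Weyl orbit of $x$ survives if $k=r$.

Let $k=r$. The Jacquet integrals restrict onto all Whittaker functionals of the finite group on $e_xI_p(-\rho_r)$, as one sees on the big cell. So it remains to decide when $e_x\Theta$ is generic for the finite group. For $x_0$ it contains an irreducible principal series, which is generic. For $x_1$ it contains one of the two constituents of the principal series attached to $z=(1,\dots,r)$. For the last simple reflection $s$, the operator $q^{1/2}s^{-1}e_{sC}$ separates these constituents, with eigenvalues $\pm1$. By \eqref{step} its eigenvalue on the generic one is $G(2r)$. By Lemma \ref{alcove}(2) its eigenvalue on $L_z$ is $+1$.
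\end{proof}

Conjugating by the torus, we see that $\Theta_v$ is $\psi_m$-generic exactly when $\gamma_v(m)=1$, for every $v\nmid n$ and every $m$.

\subsection{Two local constants}

Let $k=r$ and $y=(r,\dots,r)$. Let $\sigma\in\mathcal N$ act by $z\mapsto(r-z_r,\dots,r-z_1)$, and put
$$v_1=\sigma e_yv_0,\qquad s=w_{2\xi_r}(1).$$
The vector $v_1$ is fixed by the standard pro-$p$ Iwahori subgroup. It spans the line of such vectors on which $T(\Oo)$ acts by $\eta^{2r}(t_1\cdots t_r)$. Assume $\gamma_p(\pi)=1$, and let $\lambda_m$ be a non-zero $\psi_m$-Whittaker functional. For a unit $u$ define
$$\alpha_p(u)=\frac{\lambda_u(v_1)}{\lambda_u(v_0)},\qquad
\beta_p=\frac{q^{1/2}}{2}\cdot\frac{\lambda_\pi\bigl(t(\pi^{-1})sv_1\bigr)}{\lambda_\pi(v_0)}.$$

\begin{lem}\label{constants}
These numbers are non-zero, $\alpha_p(u)=\eta(u)^{-r^2}\alpha_p(1)$, and
$$\alpha_p(1)/\beta_p=2\,q^{-r(r+1)/2}\,G(1)G(3)\cdots G(2r-1).$$
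\end{lem}

\begin{proof}
Let $D(z,z')$ count the walls strictly separating $z$ and $z'$. The points $0,x_0,x_1,y$ lie in the closure of the convex region $r>z_1>\dots>z_r>0$, which meets no big wall. So for $x=x_0,x_1$, Lemma \ref{alcove} gives
$$e_xv_0=q^{-D(0,x)/2}v_C,\qquad e_xe_yv_0=q^{-(D(0,y)+D(y,x))/2}v_{C'},$$
where $C'$ is the alcove of the region at $x$ which faces $y$.

The element $\sigma$ fixes $x_0$, interchanges $0$ and $y$, and takes $C'$ to $C$. The separating roots are all the $\xi_j+\xi_l$ with $j\le l$. By \eqref{proj} and \eqref{gallery},
$$\alpha_p(u)=q^{-D(0,y)/2}\prod_{1\le a<b\le r}G(2a+2b-2)\prod_{a=1}^r\eta(u)^{1-2a}G(2a-1).$$

The element $w=t(\pi^{-1})s\sigma$ acts by $z\mapsto(r+1-z_r,\dots,r+1-z_2,\,z_1-r+1)$. It fixes $x_1$ and takes $C'$ to $C$, and $x_1-wy=(r-1,\dots,0)$ is dominant. The separating roots are those above, except $2\xi_1$. Counting walls gives
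$$D(y,x_1)=D\bigl(0,(r-1,\dots,0)\bigr)=D(0,x_1)-r(r+1)+1.$$
Hence
$$\beta_p=\tfrac12\,q^{(r(r+1)-D(0,y))/2}\prod_{1\le a<b\le r}G(2a+2b)\prod_{a=1}^{r-1}G(2a).$$
The quotient of the two double products telescopes to $\prod_{b=1}^rG(2b)/G(4b-2)$. Finally $G(2r)=1$, and $\prod_bG(4b-2)=1$ because $G(j)G(n-j)=1$.
\end{proof}

\section{Whittaker coefficients and constant terms}\label{ct}

We begin on $\ov{SL}_2$. Write $M(s)$ for the global intertwining operator, and $M_Sf(g)=\int_{F_S}f(wx(z)g)\,dz$. This integral converges on $I(s)$ for $\operatorname{Re}s>0$. On vectors spherical outside $S$ we have $M(s)=\zeta^S(ns)\zeta^S(1+ns)^{-1}M_S$.

\begin{lem}\label{rankone}
Let $J$ be an automorphic function on $\ov{SL}_2(\A)$, spherical outside $S$. Suppose $J_N=J^0+J^1$, where $J^0\in I(\nu)$ with $\nu\geq1/n$, and where $J^1$ and its derivatives decrease rapidly in the cusp. If $J^1$ vanishes on $\ov T(\A)$, then so does $M_SJ^0$.
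\end{lem}

\begin{proof}
Truncate $J$ by subtracting $J^0$ above a large height $Y$. The result $J'$ is rapidly decreasing. Let $f_s$ be a holomorphic section of $I(s)$ with the opposite genuine character, spherical outside $S$. Unfolding for large $\operatorname{Re}s$, as in \cite{Za}, gives
\begin{equation}\label{zagier}
\int J'E(f_s)=\int_{T(F)N(\A)\backslash SL_2(\A)}J^1f_s+\langle J^0,f_s\rangle\frac{Y^{s+\nu}}{s+\nu}-\langle J^0,M(s)f_s\rangle\frac{Y^{\nu-s}}{s-\nu}.
\end{equation}
The brackets denote integration over the norm one torus and the maximal compact subgroup.

Fix $t\in\ov T(\A)$. By the Dixmier--Malliavin theorem, $J$ is a finite sum of convolutions $\varphi_j*J_j$, with $\varphi_j\in C_c^\infty(\ov{SL}_2(F_S))$ and with $J_j$ having constant terms of the same shape. Let $f_{j,s}$ be the section representing the functional $f\mapsto(\varphi_j*f)(t)$ on $I(-s)$. Add the identities \eqref{zagier} for the pairs $(J_j,f_{j,s})$. The first terms on the right add up to the Mellin transform of $J^1$ along $Zt$, which is zero.

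At $s=\nu$ the function $\zeta^S(ns)$ is non-zero or has a pole. The Eisenstein series, and hence the left side, has no worse a pole there. Divide by $\zeta^S(ns)$ and take the residue at $s=\nu$. Only the last term contributes, and it gives a non-zero multiple of $M_SJ^0(t)$.
\end{proof}

Say that an automorphic function on $\ov G_k(\A)$ has \emph{theta exponents} if, for every $j$, its constant term along the parabolic with Levi factor $GL_1^j\times G_{k-j}$ transforms under $Z\cap\ov{GL}{}_1^j$ as those of $\Theta_k$ do.

\begin{prop}\label{key}
Let $k\leq r$ and let $m\in F^*$ be a unit outside $S$. Let $\phi$ have theta exponents and be spherical outside $S$. If $W_m(g\phi)=0$ for all $g\in\ov G_k(\A^S)$, then $\Jac_S(\phi_N)=0$.
\end{prop}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Assume first that $k\geq2$.

\emph{Step 1: localization at $S$.} We construct an integral operator $R$ on smooth representations of $\ov G_k(F_S)$ of moderate growth, such that every continuous $\psi_m$-Whittaker functional satisfies
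\begin{equation}\label{R}
\lambda(h(c)xRv)=B(c,x)\lambda(v)\qquad(c\in F_S^*,\ x\in X(F_S)).
\end{equation}
Here $B=B_1(c)B_2(x_2)\cdots B_k(x_k)$ is a non-negative bump function supported near $(1,0)$.

Put $x_1=c$. Let $p_1(a)=h(a)$, and for $j\geq2$ let $p_j$ be the $j$-th root group of $X$. Let $y_j$ be the root group of $\xi_1-\xi_{j+1}$ for $j<k$, and of $\xi_1+\xi_k$ for $j=k$. If $x_{j+1}=\dots=x_k=0$, conjugation by $h(c)x$ takes $y_j(b)$ into $N$. There $\psi_m$ has the value $\psi(c_jx_jb)$, with $c_j=\pm1$ for $j<k$ and $c_k=\pm2m$. Put
$$R_jv=\int_{F_S}y_j(b)\Bigl(\int B_j(a)\psi(-c_jab)\,p_j(a)^{-1}v\,da\Bigr)db .$$
The inner integral decreases rapidly in $b$. On the set $x_{j+1}=\dots=x_k=0$, Fourier inversion shows that inserting $R_j$ multiplies $\lambda(h(c)xv)$ by $B_j(x_j)$ and deletes the factor $p_j(x_j)$. So $R=R_k\cdots R_1$ satisfies \eqref{R}. Take $\Phi_S=1$ on the support of $B_k$.

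\emph{Step 2: a function on $\ov G_{k-1}$.} Let $\Pi$ be a smooth representation of moderate growth of the cover of $(GL_1\times G_{k-1})(F_S)$, on which $Z\cap\ov{GL}_1$ has exponent $\nu_1$, with $\operatorname{Re}\nu_1>-\frac12$. For $f$ in the induced representation and a Whittaker functional $\mu$ on $\Pi$, put
$$J_\mu(g)=\int_{X(F_S)}\mu\bigl((Rf)(xg)\bigr)\ov{\omega(g)\Phi_S(x_k)}\,dx .$$
This is a section with exponent $\nu_1+\frac12$. We claim that there is one vector $f^\flat\in\Pi$ with $M_SJ_\mu(1)=\mu(f^\flat)$ for all $\mu$.

Integrate in the order $x_2,\dots,x_k$. For $j<k$, right translation by $y_j(b)$ multiplies the integrand in $x_j$ by $\psi(c_jx_jb)$. So at a finite place the integral may be restricted to a compact set independent of $\mu$. At a complex place, integration by parts inserts any power of $(1+|x_j|^2)^{-1}$. The integral in $x_k$ is against a Schwartz function. The integral $M_S$ converges absolutely by the Iwasawa decomposition. All the integrals now converge in $\Pi$, which proves the claim.

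\emph{Step 3: comparison with the Jacquet integral.} Let $f\in I_S(\nu)$ and let $\mu$ be the Jacquet integral of $G_{k-1}$. We claim that
\begin{equation}\label{flat}
\Jac_S(f^\flat)=c(\nu)\Jac_S(f),\qquad\text{with } c(\nu)\neq0\text{ for real }\nu .
\end{equation}
By analytic continuation we may compute in the cone of absolute convergence. Let $U$ be the unipotent radical with Levi factor $GL_1\times G_{k-1}$, let $w=w_{2\xi_1}(1)$, and put
$$\Jac^c(f)=\int_{U}\mu(f(wu))\psi(-cu_{1,2})\,du .$$
Consider $\iint\Jac^c(xRf)\ov{\Phi_S(x_k)}\,dc\,dx$. Near $c=1$ the functional $\Jac^c$ is $\Jac_S\circ h(c)$ times a power of $|c|$. So by \eqref{R} the double integral is $c(\nu)\Jac_S(f)$, where $c(\nu)$ is the integral of $B$ against that power.

On the other hand, integration in $c$ sets $u_{1,2}=0$. Moving $p_j(x_j)$ to the left produces the factor $\psi(\pm x_ju_{1,j+1})$, so integration in $x_2,\dots,x_{k-1}$ sets $u_{1,3},\dots,u_{1,k}$ to zero in turn. There remain the roots $\xi_1+\xi_j$, which $w$ conjugates to $X$, and the root $2\xi_1$. Let $b$ and $z$ be the coordinates at $\xi_1+\xi_k$ and $2\xi_1$. Integration in $x_k$ gives the Fourier transform at $\pm2mb$ of $\psi(mzx_k^2)\ov{\Phi_S(x_k)}$. Up to a constant this is the factor $\ov{\omega(wx(z))\Phi_S}$ in $M_SJ_\mu(1)$. This proves \eqref{flat}.

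\emph{Step 4: the global argument.} Apply Step 2 to the constant term of $\phi$ along $U$. We obtain a function $\phi^\flat$ on the cover of $(GL_1\times G_{k-1})(\A)$, spherical outside $S$ and with theta exponents in the second variable. Let $t'$ be a dominant element of the torus of $G_{k-1}(\A^S)$. Put $J=\FJ_{k-1}(t'R\phi,\Phi)$, with $\Phi$ unramified outside $S$. This function is spherical outside $S$. The exponent of $J^0$ is
$$\frac12-\frac{2k-1}{n}=\frac{2(r-k)+1}{n}\geq\frac1n .$$
By \eqref{J}, \eqref{R} and the hypothesis, $J^1$ vanishes on the torus. By Lemma \ref{rankone}, $M_SJ^0(t_1)=0$ for all $t_1\in\ov{GL}_1(\A)$.

In the integral over $X(\A^S)$, apply the Iwasawa decomposition to $t'^{-1}xt'$. The set where this element is integral contributes a non-zero multiple of $W_m(t_1t'\phi^\flat)$. Elsewhere, the last $k-1$ coordinates of its torus part have valuations $\leq0$, not all zero. So the remaining terms involve $W_m(t_1't''\phi^\flat)$, where the sum of the valuations of the coordinates of $t''$ is smaller than for $t'$. These terms vanish if $t''$ is not dominant. By induction on this sum, $W_m(t_1t'\phi^\flat)=0$ for all $t_1,t'$. The case $k-1$ now gives $\Jac_S(\phi^\flat_N)=0$, and \eqref{flat} finishes the proof.

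For $k=1$, use the root $2\xi_1$ and the kernel $\psi(-ma^2b)$ in Step 1. This gives \eqref{R} for $c$ near $1$, and we take $\Phi_S\geq0$ supported there. Fourier inversion gives $M_SJ^0=\int\ov{\Phi_S(c)}\Jac^{c^2}(R\phi_N)\,dc$ up to a constant, where $\Jac^{c^2}$ is the Jacquet integral for $\psi_{mc^2}$. Lemma \ref{rankone} applies as before.
\end{proof}

Let $\mathcal A(S)$ be the space of automorphic functions on $\ov G_r(\A)$ which, at each $p\notin S$, are spherical and generate $\Theta_p$ or $0$.

\begin{thm}\label{locglob}
Let $m\in F^*$ and suppose that every $\Theta_v$ is $\psi_m$-generic. Then $W_m\neq0$ on $\Theta$, and every $\Theta_v$ has a unique $\psi_m$-Whittaker model. If $m$ is a unit outside $S$, there is a non-zero $e\in\T(-\rho_r)$ such that
$$\Jac_S(\phi_N)=W_m(\phi)\,e\qquad\text{for all }\phi\in\mathcal A(S).$$
\end{thm}

\begin{proof}
The constant terms of $\phi\in\mathcal A(S)$ transform correctly under the relevant part of $Z$ at each $p\notin S$. By weak approximation $\phi$ has theta exponents. If $W_m(\phi)=0$, then $W_m(g\phi)=0$ on $\ov G_r(\A^S)$ by Lemma \ref{local}, so $\Jac_S(\phi_N)=0$ by Proposition \ref{key}. This gives the identity. Local genericity gives $e\ne0$ and $W_m\neq0$ on $\Theta$. The identity shows that $\otimes_{v\in S}\Jac_v(\Theta_v)$ is one dimensional, which gives uniqueness.
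\end{proof}

\section{Descent from $Sp_{4r}$}\label{descent}

Let $\widehat\Theta$ be the $\epsilon'$-genuine theta representation of $\ov G_{2r}(\A)$. For $\phi\in\widehat\Theta$ put $D_m(\phi,\Phi)=\FJ_r(\phi,\Phi)$. This is an $\epsilon$-genuine function on $\ov G_r(\A)$.

Let $e_1,\dots,e_r,f_1,\dots,f_r$ be the basis of the standard Lagrangian, where the $f_j$ belong to $G_r$. Let $V$ be the unipotent radical with Levi factor $\prod_jGL(\langle e_j,f_j\rangle)$, and embed $GL_2$ diagonally in this Levi factor. Put $d(a,a')=\operatorname{diag}(a,a')\in GL_2$, so that $d(1,a')=t(a')\in G_r$.

A binary quadratic form $\mathsf T$ is a linear form on the middle symmetric block of $V$. It defines the character $\psi(\sum_{j<r}\operatorname{tr}v_{j,j+1}+\mathsf T(v_{r,r+1}))$ of $V$. Let $A_{\mathsf T}$ be the corresponding Fourier coefficient on $\widehat\Theta$. Then
\begin{equation}\label{equiv}
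A_{\mathsf T}\circ g=A_{\mathsf T\circ g}\qquad(g\in GL_2(F)).
\end{equation}
We write $A_{m,m'}$ for the form $mx^2+m'y^2$, and $A_H$ for $2xy$.

Write $(a\leftarrow b)$ for the root group which adds multiples of the basis vector $a$ to $b$. Let $Y$ be the abelian group generated by the $(e_j\leftarrow f_l)$ with $l\le j$. Let $y_r$ be the last row of $y\in Y$. For a local or global functional $A$ put
$$E(A)(\phi,\Phi)=\int_YA(y\phi)\ov{\Phi(y_r)}\,dy .$$
At a good place, let $\Phi_\mu$ be the characteristic function of $\Oo^r+(0,\dots,0,\mu)$. Let $u(\mu)=\left(\begin{smallmatrix}1&\mu\\0&1\end{smallmatrix}\right)\in GL_2$. It lies in $Y$.

\begin{lem}\label{exchange}
We have $W_{m'}(D_m(\phi,\Phi))=E(A_{m,m'})(\phi,\Phi)$. The map $E$ is injective on local functionals with the equivariance of $A_{m,m'}$. At a good place, $E(A)(v_0,\Phi_\mu)=A(u(\mu)v_0)$.
\end{lem}

\begin{proof}
Unfolding $\theta_\Phi$ produces the integral over $y_r$. Now exchange $(e_j\leftarrow f_l)$ with $(f_l\leftarrow e_{j+1})$, taking $j=r-1,\dots,1$ and, for each $j$, taking $l=1,\dots,j$. Their commutator is $(e_j\leftarrow e_{j+1})$, on which the character is non-trivial. Their other commutators with the current integration group stay in that group and have trivial character. So the root exchange lemma applies, and each exchange is injective, see \cite[Chapter 7]{GRS} and \cite[\S2.2]{FG1}. The final group is $V$.

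For the last assertion write $y=u(\mu)y'$, so that the last row of $y'$ is integral. Suppose the rows below row $j$ are integral, and absorb them into $v_0$. Translating $v_0$ by $(f_l\leftarrow e_{j+1})$ with parameter $b\in\Oo$ multiplies the integrand by $\psi(by'_{jl})$. So row $j$ is integral on the support of the integrand. By induction all of $y'$ is integral.
\end{proof}

\begin{lem}\label{localdescent}
Let $p$ be good, and let $m$ be a unit or $m=\pi$. Let $b_\mu$ be the image of $(v_0,\Phi_\mu)$ in $\mathcal F=\FJ_r(\widehat\Theta_p)$.\\
(1) $\operatorname{Hom}(\mathcal F,I_p(-\rho_r))$ has dimension at most $1$.\\
(2) There is a homomorphism $\iota:\Theta_p\to\mathcal F$ with $\iota(v_0)=b_0\neq0$ if $m$ is a unit, and $\iota(v_1)=b_0$ if $m=\pi$.\\
(3) Let $m=\pi$ and $\gamma_p(\pi)=1$. Then $b_{1/\pi}=\iota(v_2)+b^-$, where $t(-1)b^-=-b^-$ and $\lambda_\pi(t(i/\pi)v_2)=\beta_p\lambda_\pi(v_0)$.
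\end{lem}

\begin{proof}
Iterate \eqref{JU}. By Lemma \ref{local}, the Borel Jacquet module of $\FJ_\ell(\Theta_k)$ is zero for $\ell>r$. So the Borel Jacquet module of $\mathcal F$ is $\T_p(-\rho_r)$ tensored with the Whittaker coinvariants of the $\epsilon'$-genuine $\Theta_r$. Here we used that adding $\frac12$ to the first $r$ coordinates of $-\rho_{2r}$ gives $-\rho_r$. This module is irreducible or zero, which proves (1). If $m$ is a unit, $b_0$ has a non-zero image in it.

If $m$ is a unit, $b_0$ is spherical. If $m=\pi$, the functions on $(\pi^{-1}\Oo/\Oo)^r$ carry the Weil representation of $G_r(\mathbb F_q)$, so $b_0$ transforms under the Iwahori subgroup as $v_1$ does. In both cases $b_0$ is fixed by a pro-$p$ Iwahori subgroup. Hence every non-zero subquotient of the module it generates has a non-zero Jacquet module. That module is therefore zero or an irreducible submodule of $I_p(-\rho_r)$. This proves (2).

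In the finite Weil representation, $sb_0=\gamma_p(\pi)q^{-1/2}\sum_\mu b_\mu$, with $\mu\in\pi^{-1}\Oo/\Oo$. For $z\in\Oo$, the element $x_{2\xi_r}(z)$ multiplies $b_\mu$ by $\psi(-\pi\mu^2z)$. Let $v_2$ be $q^{1/2}/2$ times the component of $sv_1$ with character $\psi(-z/\pi)$. Then $\iota(v_2)=\frac12(b_{1/\pi}+b_{-1/\pi})$, and $t(-1)$ interchanges $b_{\pm1/\pi}$. The functional $\lambda_\pi\circ t(i/\pi)$ has character $\psi_{-1/\pi}$, so it kills the other components of $sv_1$. Since $t(i)\in Z$ fixes $sv_1$, (3) follows.
\end{proof}

\begin{lem}\label{hyperbolic}
Suppose that infinitely many pairwise coprime squarefree non-units $m\in\Oo_S$ make every $\Theta_v$ $\psi_m$-generic. Then the functional $\phi_S\mapsto A_H(\phi_S\otimes v_0)$ is non-zero. It is invariant under $d(a,a^{-1})$ for $a\in F_S^{*2}$.
\end{lem}

\begin{proof}
We first show that $A_H\neq0$. At a good place $p$, the Siegel Jacquet module of $\widehat\Theta_p$ is an irreducible theta representation of a cover of $GL_{2r}$. It is generic by \cite[Theorem 1.1]{Ga}, since $2r$ consecutive integers are distinct modulo $2r$.

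As in \cite{KP}, this makes the Siegel constant term globally generic. Indeed, take a non-zero function in it whose component at $p$ lies in the bottom Bernstein--Zelevinsky layer for the mirabolic group $P$. Its constant terms vanish on $P(F_p)GL_{2r}(\A^p)$. If its Whittaker coefficient vanished too, the function would vanish on this set, and hence everywhere by weak approximation.

So $\widehat\Theta$ has a non-zero degenerate Whittaker coefficient for the regular nilpotent element of $GL_{2r}$. The neutral coefficient for this element is $A_H$. A non-zero degenerate coefficient forces the neutral one to be non-zero, by \cite[Theorem C]{GGS}; see \cite[\S1.2]{GGKPS} for covers.

Fix $p\notin S$, and one of the given $m$ which is prime to $p$. Put $m'=-1/m$. By Lemma \ref{localdescent}, each $D_m(\phi,\Phi)$ lies in $\mathcal A(S')$ for large $S'$. By Theorem \ref{locglob}, $E(A_{m,m'})$ is obtained by applying $\Jac_{S'}$ to its constant term. By Lemma \ref{localdescent}(1),(2), this functional has a tensor factor at $p$, which is non-zero on $(v_0,\Phi_0)$. The form $mx^2+m'y^2$ is equivalent to $2xy$ by a rational matrix in $K_p$. By Lemma \ref{exchange} and \eqref{equiv}, $A_H$ has a tensor factor at $p$ which is non-zero on $v_0$.

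Therefore $A_H=A_S\otimes A^S$ with $A^S(v_0)\neq0$. By \eqref{equiv}, $A_S$ is an eigenvector for the rational orthogonal group of $2xy$. By density it is one for the cover of this orthogonal group over $F_S$. Finally $d(b^2,b^{-2})$ is the commutator of $d(b,b^{-1})$ with the interchange of the two variables. This holds in the cover because $(b,b)=1$.
\end{proof}

\section{Main result}\label{last}

Fix $m_0\in F_S^*$ and $\varphi_S\in\otimes_{v\in S}\Theta_v$. Let $m\in\Oo_S$ be squarefree and lie in $m_0F_S^{*n}$. Write $m=m_0a^2$, where $a\in F_S^*$ is a $2r$-th power, and define
$$\tau_0(m)=W_m\bigl(t(a)^{-1}\varphi_S\otimes v_0\bigr),\qquad\tau(m)=(Nm)^{r(r+1)/4}\tau_0(m).$$
These do not depend on the choice of $a$, since $t(-1)$ acts trivially on each $\Theta_v$.

\begin{thm}\label{main}
There is a constant $C=C(m_0,\varphi_S)$ such that, for all these $m$,
$$\tau(m)^2=C\prod_{j=1}^rg_{2j-1}(m)\prod_{p\mid m}\bigl(1+\gamma_p(m)\bigr).$$
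If some $\psi_{m_0}$-Whittaker functional on $\otimes_{v\in S}\Theta_v$ is non-zero on $\varphi_S$, then $\tau(m)\neq0$ whenever $\gamma_p(m)=1$ for all $p\mid m$.
\end{thm}

\begin{proof}
We may assume that such a functional exists, as otherwise $\tau=0$. If some $\gamma_p(m)=-1$, then $\tau(m)=0$ by Lemma \ref{local}. Let $\mathcal M$ be the set of the remaining $m$, and assume that it is not empty. By Theorem \ref{locglob}, $\tau_0(m)\neq0$ on $\mathcal M$. By the product formula for $\gamma_v$, the set $\mathcal M$ contains every prime element of $\Oo_S$ in $m_0F_S^{*n}$. By Dirichlet's theorem these generate infinitely many ideals, so Lemma \ref{hyperbolic} applies.

Apply Theorem \ref{locglob} to the set $S\cup\{p\mid m\}$. For $\phi\in\mathcal A(S)$, the factors $\Jac_p(v_0)\neq0$ at $p\mid m$ do not depend on $\phi$. Comparing $\phi$ with $\varphi_S\otimes v_0$, we obtain
\begin{equation}\label{kappa}
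W_m(t(a)^{-1}\phi)=\kappa(\phi)\tau_0(m)\qquad(\phi\in\mathcal A(S),\ m\in\mathcal M).
\end{equation}
Here $\kappa(\phi)$ is the ratio of the Jacquet integrals of $\phi_N$ and of $\varphi_S$, taken over $S$ with the character $\psi_{m_0}$. It does not depend on $m$.

From now on we restrict each $A_{\mathsf T}$ to vectors spherical outside $S$, and we take $E$ over $F_S$. Let $m\in\mathcal M$ and let $(\phi_S,\Phi_S)$ be data at $S$. Apply $D_m$ to $(d(a,1)^{-1}\phi_S,\,|a|^{r(r+1)/2}\Phi_S(a\,\cdot))$ at $S$ and to $\iota(v_0)$ at all other places. The result lies in $\mathcal A(S)$. Let $C_m(\phi_S,\Phi_S)$ be its image under $\kappa$.

Let $m'=m_0a'^2\in\mathcal M$ be prime to $m$. Apply Lemma \ref{exchange} with $\Phi_0$ outside $S$. At $p\mid m$ the descent has the component $\iota(v_1)$. By local uniqueness, replacing it by $\iota(v_0)$ costs the factor $\alpha_p(m')$. Rescaling $Y$ and using \eqref{kappa}, we get
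\begin{equation}\label{first}
E\bigl(A_{m,m'}\circ d(a,a')^{-1}\bigr)=|a'|^{-r^2/2}\,\tau_0(m')\prod_{p\mid m}\alpha_p(m')\cdot C_m .
\end{equation}

Next take $m'=-1/m$, and use $\Phi_{1/m}$ outside $S$. The matrix
$$P_m=\begin{pmatrix}1&1/m\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-m/2&1\end{pmatrix}$$
takes $mx^2-y^2/m$ to $2xy$, and its second factor is integral outside $S$. We lift it as a product of unipotent elements. By Lemma \ref{exchange} and \eqref{equiv}, the $\psi_{-1/m}$-coefficient of this descent is $E(A_H\circ P_m^{-1})$. With $d=d(a,a^{-1})$ we have $P_m=d^{-1}P_{m_0}d$ over $F_S$. So Lemma \ref{hyperbolic} gives
$$A_H\circ P_m^{-1}d^{-1}=A_H\circ P_{m_0}^{-1}\neq0 .$$

We compute the same coefficient by Lemma \ref{localdescent}(3). A term containing some $b^-$ has zero constant term, because $t(-1)$ acts trivially on $I_p(-\rho_r)$. By Theorem \ref{locglob} it has zero Whittaker coefficient. For the remaining term use $W_{-1/m}=W_m\circ t(i/m)$, together with $t(i/m)t(a)=t(a)^{-1}t(i/m_0)$ at $S$. Rescaling as before, with $a'=a^{-1}$, we obtain
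\begin{equation}\label{second}
E\bigl(A_H\circ P_{m_0}^{-1}\bigr)=|a|^{r^2/2}\,\tau_0(m)\prod_{p\mid m}\beta_p\cdot C_m\circ t(i/m_0).
\end{equation}
Neither the left side nor the action of $t(i/m_0)$ on the data depends on $m$.

Put $\varrho(m)=\tau_0(m)^2\prod_{p\mid m}\beta_p/\alpha_p(1)$. Eliminate $C_m$ from \eqref{first} and \eqref{second}, and use the injectivity of $E$. We find a fixed functional $A_0\neq0$ such that, for coprime $m,m'\in\mathcal M$,
$$A_{m,m'}\circ d(a,a')^{-1}=\Bigl[\,|aa'|^{-r^2/2}\,\tau_0(m)\tau_0(m')\prod_{p\mid m}\epsilon\bigl((m',m)_p\bigr)^{-r^2}\Bigr]\varrho(m)^{-1}A_0 .$$
The bracket is symmetric in $m$ and $m'$. This follows from Hilbert reciprocity, since $(m',m)_v=(m_0,m_0)_v=1$ for $v\in S$. By \eqref{equiv}, interchanging $m$ and $m'$ composes the left side with the fixed element $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

Hence $\varrho(m)/\varrho(m')$ has the same value $c\ne0$ for all coprime ordered pairs. Three pairwise coprime elements give $c^2=c$, so $c=1$. Any two elements of $\mathcal M$ are prime to a third, so $\varrho$ is constant. Lemma \ref{constants} now gives the formula.
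\end{proof}

\section{Genericity when $r$ is a power of $2$}\label{app}

\begin{thm}\label{dyadic}
Let $r$ be a power of $2$. At every place, $\Theta_v$ is $\psi_m$-generic if and only if $\gamma_v(m)=1$. Hence $\Theta$ is $\psi_m$-generic if and only if $\gamma_v(m)=1$ for all $v$.
\end{thm}

\begin{proof}
Only the dyadic places remain. The field $\mathbb Q(\mu_{2n})$ has one dyadic place. So by Krasner's lemma we may assume that $F$ has only one. The global identity $M(-s)M(s)=1$ on $\ov{SL}_2$, and the Gindikin--Karpelevich formula at the other places, then give at every finite place (compare \cite{Ta})
\begin{equation}\label{planch}
M_v(-s)M_v(s)=c_v\frac{\zeta_v(ns)\zeta_v(-ns)}{\zeta_v(1+ns)\zeta_v(1-ns)},\qquad c_v\neq0 .
\end{equation}

Let $\nu=(2(r-k)+1)/n$. If $\Theta_{k,v}$ is not $\psi_m$-generic, then by \eqref{JU} the only exponent of $\FJ_{k-1}(\Theta_{k,v})$ is $\nu$. So $M_v(\nu)$ kills the image of every map from this module to $I_v(\nu)$. A non-zero such map exists if $\Theta_{k-1,v}$ is generic. For $k<r$ the operator $M_v(\nu)$ is injective by \eqref{planch}. By induction, $\Theta_{r-1,v}$ is $\psi_m$-generic for every $m$.

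We claim that, for $m\in F^*$, there cannot be exactly one place $v$ at which $\Theta_v$ is not $\psi_m$-generic. Suppose there is, and take $k=r$, $\nu=1/n$. Then $J^1=0$ and $M_vJ^0=0$ for all data from $\Theta$. In \eqref{zagier} take a factorizable $f_s$ with $M_v(\nu)f_{\nu,v}=0$. The Eisenstein series is holomorphic at $\nu$, so $\langle J^0,M(s)f_s\rangle$ vanishes there.

At $s=\nu$, the component of $M(s)f_s$ at $v$ is proportional to the derivative $f'$ of $M_v(s)f_{s,v}$. Since \eqref{planch} has a simple zero, $M_v(-\nu)f'$ is a non-zero multiple of $f_{\nu,v}$. The principal series has length two, so the vectors $f'$ fill the cokernel of $M_v(\nu)$. This cokernel is dual to the kernel in which $J^0$ lies. Hence the product of the intertwining operators away from $v$ already kills $J^0$.

Now repeat the proof of Proposition \ref{key} with $S\ni v$. At $v$, omit $M_v$ and $R_1$. The operators $R_2,\dots,R_r$ then reduce the integral over $X(F_v)$ to evaluation at the identity; for $r=1$ take $\Phi_v(0)\ne0$ instead. We find that $\Theta$ is killed by the product of the Jacquet integral of $G_{r-1}$ at $v$ with those of $G_r$ at the other places of $S$. Each factor is non-zero. This contradiction proves the claim.

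Finally, fix a square class at the dyadic place $v$. Choose a prime element $m$ of $\Oo_S$ in this class, with Weil index $1$ at the other places of $S$. By the product formula, $\gamma_v(m)=\gamma_p(m)$ at the prime $p=(m)$. At all other places $\Theta$ is locally $\psi_m$-generic. By the claim, $\Theta_v$ is generic if and only if $\Theta_p$ is, that is, if and only if $\gamma_v(m)=1$. The global statement follows from Theorem \ref{locglob}.
\end{proof}

\end{document}
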